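\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\epsilon}
\newcommand{\ph}{\varphi}
\newcommand{\oV}{\overline V}

\begin{document}

\begin{center}{\LARGE\bf An asymptotic existence theorem\\[.5ex]
for supernatural bundles}\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

We prove that a projective Cohen--Macaulay variety carries supernatural bundles of every type whose roots are far enough apart.

\begin{thm}\label{main}
For each $n\ge1$ there is an integer $c(n)$ with the following property. Let $X$ be an integral Cohen--Macaulay projective variety of dimension $n$ over an algebraically closed field, let $\cO_X(1)$ be very ample, and let $r\ge1$ be an integer such that
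\begin{equation}\label{r}
H^i(X,\cO_X(t))=0\quad\text{for } i>0,\ t\ge r\quad\text{and for } i<n,\ t\le -r .
\end{equation}
Then any integers $z_1>\dots>z_n$ satisfying
$$z_i-z_{i+1}\ \ge\ c(n)\,r\qquad(1\le i<n)$$
are the roots of a supernatural vector bundle on $X$.
\end{thm}

As in [ES1], a non-zero bundle $E$ is called \emph{supernatural} with roots $z_1>\dots>z_n$ if $H^i(X,E(t))=0$ unless $z_{i+1}<t<z_i$, where $z_0=+\infty$ and $z_{n+1}=-\infty$. The roots then determine the cohomology table $(h^i(E(t)))_{i,t}$ up to a scalar. An integer $r$ satisfying (\ref{r}) always exists. If $X$ is smooth and the characteristic is zero, Kodaira's theorem allows any $r\ge1$ for which $\omega_X^{-1}(r)$ is ample. The theorem also has a version for real roots.

\begin{cor}\label{natural}
Let $X$ and $r$ be as in the theorem. Let $f\in\mathbb Q[t]$ be monic of degree $n$, with $n$ real roots at mutual distance at least $c(n)r+1$. Then some multiple of $f$ is the Hilbert polynomial of a non-zero vector bundle on $X$ each of whose twists has at most one non-zero cohomology group.
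\end{cor}

\begin{rem}
A variety which carries a supernatural bundle is necessarily Cohen--Macaulay. Some condition on the gaps is also necessary, by the examples recalled next.
\end{rem}

Eisenbud and Schreyer [ES1] showed that on $\PP^n$ all root sequences occur, and that the corresponding tables span the extremal rays of the cone of cohomology tables of vector bundles. By finite projection, the cone of $X$ lies inside that of $\PP^n$, and the problem is to find which of these rays it contains. It contains them all as soon as it contains the one with roots $-1,\dots,-n$, that is, when $X$ has an Ulrich bundle [ES2]. Existence was asked for in [ESW], and holds for instance on smooth curves [ESW] and smooth complete intersections [HUB]. It is now known to fail in general. Anghel [An] found smooth complex surfaces without Ulrich bundles, Lopez [Lo] gave examples in all higher dimensions, and Genc and Lopez [GL] gave varieties without supernatural bundles with bounded roots. Theorem \ref{main} says that every missing ray has a small gap.

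In the positive direction, Coskun and Huizenga [CH] construct Ulrich bundles on any smooth complex surface for all large multiples of the polarisation. This is the case $n=2$ for such surfaces, without the uniform bound. In positive characteristic, the cones of tables of coherent sheaves on $X$ and $\PP^n$ have the same closure [IMW], and smooth surfaces have Ulrich bundles [P]. In higher dimension, the existence of Ulrich bundles for sufficiently ample polarisations is raised as an open question in [Lo, GL]. For multiples of $\cO_X(1)$, that is the special case $z_j=-jd$ of the theorem. An Ulrich bundle for $\cO_X(d)$ gives, through the construction of [ES2], only roots which are congruent modulo $d$. The main work here is to reach arbitrary roots, with no bound on the ratios of the gaps.

We use the covering $(\PP^1)^n\to\PP^n$, as in [ES1, B]. We also use the principle that semistability yields objects without cohomology, which is due to Faltings [F] and was put in terms of Kronecker modules in [AK]. The new ingredient is lemma \ref{uniform}. It shows that multiplication on \emph{intermediate} cohomology is semistable, uniformly in the twist.

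Sections 2--4 deduce the theorem from two lemmas, which are proved in sections 5--7.

\medskip
\noindent{\bf Outline of the proof}

It suffices to find a bundle with no cohomology at the $n$ twists $z_j$. We lift $X$ to a variety $Y$ which is finite over $(\PP^1)^n$. On $Y$ there are many line bundles whose cohomology at the twist $z_j$ sits in degree $j-1$ alone, for each $j$. We take the kernel of a generic map between sums of such line bundles. Once the dimensions have been matched, this map is bijective on cohomology, provided that multiplication never decreases the proportion of a cohomology group occupied by a subspace (see \S 3).

When the gaps have comparable sizes, we prove this property by taking traces on generic fibres (see \S 6). This gives an Ulrich bundle for one multiple $\cO_X(d)$. We then begin again, with that bundle in place of $\cO_X$. For twists divisible by $d$, the cohomology now behaves exactly as on $(\PP^1)^n$. The other twists are linked to these by pure resolutions, but a family of subspaces need not be exact on such a resolution. We enlarge the family so that its Hilbert function becomes convex. The failure of exactness is then a small fraction of the total growth of the family, and this is enough (see \S 7).

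\section{The two semistability lemmas}

From now on $X$ and $r$ are as in the theorem. We write $\ep_1,\dots,\ep_n$ for the basis of $\ZZ^n$ and $\one$ for their sum. Vectors are compared coordinate by coordinate.

\subsection{Covers and pairs}

Let $P=(\PP^1)^n$ and let $\gamma:P\to\mathrm{Sym}^n\PP^1=\PP^n$ be the quotient map. It is finite and flat, and $\gamma^*\cO(1)=\cO_P(\one)$. Let $\pi:X\to\PP^n$ be a finite morphism with $\pi^*\cO(1)=\cO_X(d)$. It is flat because $X$ is Cohen--Macaulay. We call
$$Y=X\times_{\PP^n}P$$
a \emph{cover of level $d$}. Both projections $\sigma:Y\to X$ and $p:Y\to P$ are finite and flat. For $x=c+\frac sd\one$ in the lattice $\Lambda_d=\ZZ^n+\ZZ\frac1d\one$, we put
$$\cO(x)=p^*\cO_P(c)\otimes\sigma^*\cO_X(s),\qquad H(x)=H^0(Y,\cO(x)).$$
Up to isomorphism these depend only on $x$.

\begin{defn}
Let $F$ be a coherent sheaf on $Y$, and let $q(x)$ be the number of negative coordinates of $x$. We say that $x$ is {\bf plain} if the cohomology of $F(x)$ is non-zero and concentrated in degree $q(x)$. We then denote this group by $M(x)$ and its dimension by $m(x)$. The {\bf density} of a subspace $V\subset M(x)$ is $\ph(V)=\dim V/m(x)$.

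A pair $(x,y)$ of points of $\Lambda_d$ is {\bf $h$-wide} if each interval $[x_i,y_i]$ has length $y_i-x_i\ge h$ and is disjoint from $(-h,h)$. Such a pair is {\bf semistable} for $F$ if $x$ and $y$ are plain and
$$\ph\bigl(V\cdot H(y-x)\bigr)\ge\ph(V)\qquad\text{for every subspace } V\subset M(x).$$
\end{defn}

\subsection{Intuition}

The model is $Y=P$, $F=\cO_P(-\one)$. There $M(x)$ has a monomial basis which forms a box with sides $|x_i|$. If $V$ is one half of this box, cut across the $i$-th direction, then multiplication in degree $h$ increases its density by roughly $h/|x_i|$. On an arbitrary $Y$ the picture holds only up to errors of order $r/h$. The gain absorbs these errors when all $|x_i|$ are comparable to $h$, and this is our first lemma. The second lemma allows arbitrarily large $|x_i|$, so its proof must bound the errors by the gain itself.

\subsection{The statements}

\begin{lem}[bounded lemma]\label{bounded}
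Given $n$, $K\ge1$ and $\eta>0$, there is an integer $h_1=h_1(n,K,\eta)$ with the following property. The variety $X$ has a cover of level one on which, for $F=\cO_Y$, $\rho=\deg X$ and any integer $h\ge h_1r$:
\begin{enumerate}
\item every $x\in\ZZ^n$ with all $|x_i|\ge h$ is plain, and $m(x)/(\rho\prod|x_i|)$ lies within $\eta$ of $1$;
\item every $h$-wide pair contained in $[-Kh,Kh]^n$ is semistable.
\end{enumerate}
\end{lem}

\begin{lem}[uniform lemma]\label{uniform}
There is an integer $h_2=h_2(n)$ with the following property. Let $Y$ be a cover of level $d\ge r$, and let $F$ be a coherent sheaf on $Y$ with $p_*F\simeq\cO_P(-\one)^{\rho}$, $\rho>0$. Then:
\begin{enumerate}
\item every $x\in\Lambda_d$ with all $|x_i|\ge h_2$ is plain, and $m(x)=\rho\prod|x_i|$;
\item every $h_2$-wide pair is semistable.
\end{enumerate}
\end{lem}

\section{Generic kernels}

In this section we turn semistable pairs into bundles. We rely on the following theorem, valid over any algebraically closed field. It combines King's criterion [K] with the determinantal description of semi-invariants [DW, DZ]; see [IQS] for this formulation.

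\begin{thm}\label{king}
Let $W,W'$ be vector spaces of the same finite dimension, and let $\mathcal B\subset\mathrm{Hom}(W,W')$ be a linear subspace. Suppose that $\dim\mathcal BW_0\ge\dim W_0$ for every subspace $W_0\subset W$. Then for some $N\ge1$, hence for all its multiples, $\mathcal B\otimes\mathrm{Mat}_{N\times N}$ contains an isomorphism $W^N\to W'^N$.
\end{thm}

\begin{prop}\label{kernel}
There are integers $K\ge5$, $h_0\ge1$ and a number $\eta>0$, depending only on $n$, with the following property. Let $F$ be a coherent sheaf on a cover $Y$ of level $d$, let $\rho>0$, let $h\ge h_0$ be an integer, and let $z_1>\dots>z_n$ be integers with gaps at least $Khd$. Suppose that:
\begin{enumerate}
\item every $x\in\Lambda_d$ with all $|x_i|\ge h$ is plain, and $m(x)/(\rho\prod|x_i|)$ lies within $\eta$ of $1$;
\item every $h$-wide pair whose coordinates are at most $(z_1-z_n)/d+4h$ in absolute value is semistable.
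\end{enumerate}
Then there is a non-zero vector bundle $G$ on $Y$ such that $E=\sigma_*(F\otimes G)$ satisfies $H^*(X,E(z_j))=0$ for $j=1,\dots,n$.
\end{prop}

\begin{proof}
Put $\zeta_j=z_j/d$ and $w=(-\lfloor\zeta_1\rfloor,\dots,-\lfloor\zeta_n\rfloor)$. For $1\le j,l\le n$ put
$$a_l=w+h\one+h\ep_l,\quad b=w+3h\one,\quad x_{jl}=a_l+\zeta_j\one,\quad y_j=b+\zeta_j\one .$$
The $i$-th coordinates of $x_{jl}$ and $y_j$ lie in $\zeta_j-\zeta_i+[h,3h+1)$. Hence the pair $(x_{jl},y_j)$ is $h$-wide, with $q=j-1$, and it is semistable by 2.

We first match dimensions, by solving
\begin{equation}\label{match}
\sum_{l}\alpha_l\,m(x_{jl})=\beta\,m(y_j)\qquad(j=1,\dots,n).
\end{equation}
Divide the $j$-th equation by $\rho h\prod_{i\ne j}|\zeta_j-\zeta_i|$. As $K,h_0\to\infty$ and $\eta\to0$, the coefficients tend, uniformly in all other data, to those of the system $\alpha_j+\sum_l\alpha_l=3\beta$. For given $\beta$, that system has the unique solution $\alpha_l=3\beta/(n+1)$. So we can fix $K,h_0,\eta$ in such a way that (\ref{match}) always has a solution in positive integers with $\sum\alpha_l>\beta$.

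Now consider morphisms
$$\Phi:\bigoplus_l\cO(a_l)^{N\alpha_l}\longrightarrow\cO(b)^{N\beta}.$$
For $N=1$ they induce a space $\mathcal B_j$ of maps from $W=\bigoplus_l M(x_{jl})^{\alpha_l}$ to $W'=M(y_j)^\beta$. Given $W_0\subset W$, let $V_l\subset M(x_{jl})$ be the sum of its projections to the $\alpha_l$ copies of $M(x_{jl})$, and let $V'=\sum_lV_l\cdot H(b-a_l)$. Then $\mathcal B_jW_0=V'^{\beta}$ and $\ph(V')\ge\ph(V_l)$ for all $l$. By (\ref{match}),
$$\dim\mathcal B_jW_0=\ph(V')\sum_l\alpha_lm(x_{jl})\ge\sum_l\alpha_l\dim V_l\ge\dim W_0 .$$
Thus \ref{king} applies. For $N$ sufficiently divisible, the generic $\Phi$ becomes bijective on cohomology after tensoring with $F(\zeta_j\one)$, for every $j$.

We may take $N\ge n$. The bundles $\cO(b-a_l)$ are globally generated, so the $\Phi$ which fail to be surjective at a given point of $Y$ have codimension $N(\sum\alpha_l-\beta)+1>n$. Hence the generic $\Phi$ is surjective, and so locally split. Its kernel $G$ is a non-zero vector bundle, and $F\otimes G(\zeta_j\one)$ has no cohomology. The direct image of this sheaf is $E(z_j)$.
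\end{proof}

\section{Proof of the theorem}

\subsection{A criterion}

\begin{lem}\label{criterion}
A non-zero vector bundle $E$ on $X$ with $H^*(X,E(z_j))=0$ for $j=1,\dots,n$ is supernatural with roots $z_1>\dots>z_n$.
\end{lem}

\begin{proof}
We use the Koszul complex of $n+1$ linear forms with no common zero on $X$. It shows that $H^i(E(t))=0$ as soon as $H^{i+l-1}(E(t-l))=0$ for all $l\ge1$. If $t>z_i$ then $t-l\ge z_{i+l-1}$, whenever $i+l-1\le n$. So $H^i(E(t))=0$ for $t\ge z_i$, by descending induction on $i$ and ascending induction on $t$. The same complex shows that $H^i(E(t))=0$ as soon as $H^{i-l+1}(E(t+l))=0$ for all $l\ge1$. The opposite inductions then give $H^i(E(t))=0$ for $t\le z_{i+1}$.
\end{proof}

\subsection{The theorem and its corollary}

\noindent{\bf Proof of \ref{main}.} Let $K,h_0,\eta$ be as in \ref{kernel}. We apply that proposition twice.

\noindent{\bf First step.} Put $h'=\max(h_0,h_1(n,nK,\eta))$ and $d=Kh'r$. We apply \ref{kernel} on the cover of level one given by \ref{bounded}, with $F=\cO_Y$, $h=h'r$ and the roots $-d,-2d,\dots,-nd$. Its hypotheses hold because $(n-1)d+4h\le nKh$. We obtain a non-zero vector bundle $U$ on $X$ with $H^*(U(-jd))=0$ for $1\le j\le n$.

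\noindent{\bf Second step.} Take a cover $Y$ of level $d$, defined by $\pi:X\to\PP^n$. A non-zero bundle on $\PP^n$ without cohomology at the twists $-1,\dots,-n$ is trivial [ESW, Proposition 2.1], so $\pi_*U\simeq\cO^\rho$. By flat base change, $F=(\sigma^*U)(-\one)$ satisfies $p_*F\simeq\cO_P(-\one)^\rho$. Put
$$h''=\max(h_0,h_2(n)),\qquad c(n)=K^2h'h''.$$
If the gaps of $z$ are at least $c(n)r=Kh''d$, then \ref{uniform} allows us to apply \ref{kernel} with $h=h''$. The sheaf $E=\sigma_*(F\otimes G)$ is locally free since $\sigma$ is finite and flat. It is supernatural with roots $z$ by \ref{criterion}.\qed

\medskip
\noindent{\bf Proof of \ref{natural}.} Let $\xi_1>\dots>\xi_n$ be the roots of $f$. Each factor $t-\xi_i$ is a convex combination of $t-\lfloor\xi_i\rfloor$ and $t-\lfloor\xi_i\rfloor-1$. Hence $f$ is a convex combination of the polynomials $\prod(t-z_i)$ with $z_i\in\{\lfloor\xi_i\rfloor,\lfloor\xi_i\rfloor+1\}$, and the coefficients can be chosen rational. The theorem applies to all these $z$. A suitable direct sum of the resulting bundles has Hilbert polynomial proportional to $f$. At the twist $t$, every summand has its cohomology in degree $\#\{i:t\le\lfloor\xi_i\rfloor\}$.\qed

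\section{Traces}

Here we compare a subspace of a cohomology group with its trace on a generic fibre, in the manner of the Horace method [Hi]. In this section the ground field $\kappa$ is arbitrary, $p:Y\to P$ is finite, and $F$ is a coherent sheaf on $Y$ with $p_*F$ locally free of rank $\rho>0$. We keep the notation of \S 2 for twists in $\ZZ^n$.

Let $F^D$ be the $\cO_Y$-module with $p_*F^D=\mathcal Hom(p_*F,\omega_P)$. For a line bundle $Q$ on $Y$, Serre duality on $P$ gives
\begin{equation}\label{serre}
H^q(Y,F\otimes Q)^*=H^{n-q}(Y,F^D\otimes Q^{-1}),
\end{equation}
functorially in $Q$.

\begin{defn}
Let $C\ge0$ be an integer. We say that $F$ is {\bf $C$-tame} if the following holds after any extension of $\kappa$. For every $I\subset\{1,\dots,n\}$, every fibre $Y'$ obtained by fixing the coordinates outside $I$ at rational points, and every $c\in\ZZ^I$,
$$H^q(Y',F(c))\ne0\ \Longrightarrow\ \#\{i\in I:c_i\le-C\}\le q\le\#\{i\in I:c_i<C\}.$$
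\end{defn}

This property passes to fibres, and to $F^D$ by duality. If $p_*F=\cO_P(-\one)^\rho$, then $F$ is $0$-tame.

Let $F$ be $C$-tame, let $c\in\ZZ^n$ have all $|c_l|>C$, and fix $i$. Adjoin to $\kappa$ independent transcendentals $t_1,t_2,\dots$, and let $D=D_1,D_2,\dots$ be the fibres of the $i$-th projection over them. The cohomology of $F(c)|_D$ is concentrated in degree $q'=\#\{l\ne i:c_l<0\}$. Call it $M_D$, and its dimension $m_D$; it does not depend on $c_i$. Let $N^\nu(t)$ be the cohomology in degree $q'+\nu$ of $F(c+(t-c_i)\ep_i)$. For $e\ge1$ we have exact sequences
\begin{equation}\label{residual}
0\to N^0(t-e)\to N^0(t)\to\bigoplus_{u=1}^eM_{D_u}\to N^1(t-e)\to N^1(t)\to0 .
\end{equation}
By tameness, $N^0(t)=0$ for $t\le-C$ and $N^1(t)=0$ for $t\ge C$. So $M_D$ is a quotient of $M(c)$ if $c_i>0$, and a subspace of $M(c)$ if $c_i<0$.

\begin{defn}
The {\bf trace} of a $\kappa$-subspace $W\subset M(c)$ is, after extension of scalars, its image in $M_D$ if $c_i>0$, and its intersection with $M_D$ if $c_i<0$. We put $W^+=W\cdot H^0(P,\cO_P(\ep_i))$.
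\end{defn}

\begin{lem}\label{trace}
Let $w$ be the dimension of the trace of $W$.
\begin{enumerate}
\item If $c_i>0$, then $\dim W\le(c_i+C)w$ and $\dim W^+\ge\dim W+w$.
\item If $c_i<0$, then $\dim W\ge(|c_i|-C)w$ and $\dim W^+\ge\dim W-w$.
\item We have $(|c_i|-C)m_D\le m(c)\le(|c_i|+C)m_D$. The point $c$ is plain, and
$$\rho\prod(|c_l|-C)\le m(c)\le\rho\prod(|c_l|+C).$$
\item If also $|c_i+1|>C$, then $m(c+\ep_i)=m(c)\pm m_D$, with the sign of $c_i$, and
$$\ph(W^+)\ge\Bigl(1-\frac{4C}{c_i^2-C^2}\Bigr)\ph(W).$$
\end{enumerate}
\end{lem}

\begin{proof}
The fibres $D_u$ are conjugate over $\kappa$, so the trace has dimension $w$ on each of them.

Let $c_i>0$. By (\ref{residual}), the map $M(c)\to\bigoplus M_{D_u}$ is injective for $e=c_i+C$ and surjective for $e=c_i-C$. The space $W^+$ restricts onto the trace of $W$, and the kernel of this restriction contains the product of $W$ by the equation of $D$. This gives 1.

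Let $c_i<0$. The map $\bigoplus M_{D_u}\to M(c)$ is injective for $e=|c_i|-C$ and surjective for $e=|c_i|+C$. Multiplication by the equation of $D$ maps $W$ to $W^+$, with kernel the trace. This gives 2.

The same injections and surjections give the first assertion of 3, and the rest of 3 follows by induction on $n$. The equality in 4 is (\ref{residual}) with $e=1$. Finally, 1--3 show that
$$\ph(W^+)\ge\frac{1+1/(c_i+C)}{1+1/(c_i-C)}\,\ph(W)$$
for either sign of $c_i$, and the last inequality follows.
\end{proof}

\section{The bounded lemma}

We prove a strict form of semistability, which is suited to induction on the dimension.

\begin{prop}\label{gain}
Given $n\ge0$ and $K\ge1$, there are $\lambda\in(0,1]$ and $A$ with the following property. Let $Y$ be integral, finite and flat over $P$, over any field. Let $F$ have rank one on $Y$, and suppose that $\cO_Y$ and $F$ are $C$-tame, with $C\ge1$. Let $h\ge AC$, and let $(a,b)$ be an $h$-wide pair in $\ZZ^n\cap[-Kh,Kh]^n$. If $V\subset M(a)$ and $V'\subset M(b)$ satisfy $V\cdot H(b-a)\subset V'$, then their densities $\ph,\ph'$ satisfy
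\begin{equation}\label{odds}
\ph'(1-\ph)\ge(1+\lambda)\,\ph\,(1-\ph').
\end{equation}
\end{prop}

\begin{proof}
If $n=0$, then $M(a)=M(b)$ is a line over the field $H(0)$. So $\ph=0$ or $\ph'=1$, and (\ref{odds}) holds.

Let $n\ge1$. It is enough to prove, for all $F$ as in the statement, that
\begin{equation}\label{half}
\ph'\le\tfrac34\ \Longrightarrow\ \ph'\ge(1+\lambda)\ph .
\end{equation}
Indeed this gives (\ref{odds}) when $\ph'\le\frac34$. When $\ph\ge\frac14$, we apply (\ref{half}) to $F^D$, the pair $(-b,-a)$ and the annihilators of $V'$ and $V$. We get $1-\ph\ge(1+\lambda)(1-\ph')$, which again gives (\ref{odds}). In the remaining case $\ph<\frac14$ and $\ph'>\frac34$, and (\ref{odds}) is clear.

Below, $o(1)$ denotes a quantity bounded by $C/h$ times a constant depending on $n$ and $K$. It is as small as we wish when $A$ is large. By (\ref{trace}.4), multiplication by polynomials from one point of the box $[a,b]$ to a higher one keeps at least $1-o(1)$ times the density. In particular, in proving (\ref{half}) we may assume $\ph\le\frac45$.

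Write $a=(a^\circ,a_n)$ and $b=(b^\circ,b_n)$, and take traces for $i=n$. The generic fibre $D$ is integral over $\kappa(t_1)$, so the proposition holds on $D$ with a constant $\lambda_0$. Put $\theta=\lambda_0/20$. We claim:

\begin{quote}
$(*)$ Let $a_n\le t$ and $t+C<t'\le b_n$. If the trace of $W\subset M(a^\circ,t)$ has density at least $(1-\theta)\ph$, then the trace of $W\cdot H(b^\circ-a^\circ,t'-t)$ has density at least $(1+\theta)\ph$.
\end{quote}

Indeed, since $\cO_Y$ is tame, $H(b^\circ-a^\circ,t'-t)$ spans $H^0(D,\cO(b^\circ-a^\circ))$. The sequences (\ref{residual}) commute with multiplication, so the induction hypothesis applies to the two traces. Their densities $f,f'$ therefore satisfy
$$f'\ge\frac{(1+\lambda_0)f}{1+\lambda_0f}\ge\frac{(1+\lambda_0)(1-\theta)\ph}{1+4\lambda_0/5}\ge\Bigl(1+\frac{\lambda_0}9\Bigr)(1-\theta)\ph\ge(1+\theta)\ph .$$

\noindent{\bf First case: $a_n>0$.} By (\ref{trace}.1) and (\ref{trace}.3), the trace of $V$ has density at least $(1-o(1))\ph\ge(1-\theta)\ph$. Put $\tau=a_n+C+1$, and for $\tau\le t\le b_n$ let $W_t=V\cdot H(b^\circ-a^\circ,t-a_n)$. By $(*)$ and (\ref{trace}.1), we have $\dim W_{t+1}\ge\dim W_t+(1+\theta)\ph\, m_D$, where $m_D$ is taken at $b^\circ$. Hence
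$$\dim V'\ge(1-o(1))\,\ph\, m(b^\circ,\tau)+(1+\theta)\,\ph\,(b_n-\tau)m_D .$$
Now $m(b)=m(b^\circ,\tau)+(b_n-\tau)m_D$, and
$$\frac{(b_n-\tau)m_D}{m(b)}\ge\frac{h-C-1}{Kh+C}\ge\frac1{2K}.$$
So $\ph'\ge(1+\theta/(2K)-o(1))\ph$.

\noindent{\bf Second case: $b_n<0$.} Put $\tau=b_n-C-1$. For $a_n\le t\le\tau$, define $W_t\subset M(a^\circ,t)$ by $W_{a_n}=V$ and $W_{t+1}=W_t^+$.

Suppose that the trace of some $W_t$ has density at least $(1-\theta)\ph$. By $(*)$, the trace of $V'$ has density at least $(1+\theta)\ph$. Then (\ref{trace}.2) and (\ref{trace}.3) give $\ph'\ge(1+\theta-o(1))\ph$.

Otherwise, with $m_D$ taken at $a^\circ$, (\ref{trace}.2) gives
$$\dim W_\tau\ge\ph\, m(a)-(1-\theta)\ph\,(\tau-a_n)m_D=\ph\,m(a^\circ,\tau)+\theta\ph\,(\tau-a_n)m_D .$$
As above, $(\tau-a_n)m_D\ge m(a^\circ,\tau)/(2K)$. Multiplying $W_\tau$ by polynomials into $V'$, we get $\ph'\ge(1+\theta/(2K)-o(1))\ph$.

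In all cases (\ref{half}) holds with $\lambda=\theta/(4K)$, for $A$ large.
\end{proof}

We will twice use the following standard fact [EG]. An $e$-regular vector bundle $\mathcal A$ on $\PP^n$ has a resolution
\begin{equation}\label{linear}
0\to\cO(-e-n)^{\beta_n}\to\dots\to\cO(-e-1)^{\beta_1}\to\cO(-e)^{\beta_0}\to\mathcal A\to0 .
\end{equation}

\noindent{\bf Proof of \ref{bounded}.} By Bertini's theorem, there is a finite linear projection $\pi:X\to\PP^n$ under which the preimage of some line is an integral curve. After a change of coordinates, this line is the isomorphic image under $\gamma$ of a fibre of $P\to(\PP^1)^{n-1}$. The flat projective morphism $Y\to(\PP^1)^{n-1}$ then has a geometrically integral fibre. So its generic fibre is integral [EGA, 12.2.4], and by flatness $Y$ is integral.

By (\ref{r}), the bundle $\mathcal A=\pi_*\cO_X$ is $(r+n)$-regular and $\mathcal A^\vee$ is $(r-1)$-regular. Put $C=r+2n\le(2n+1)r$. By (\ref{linear}), the bundle $p_*\cO_Y=\gamma^*\mathcal A$ has a finite left resolution by sums of $\cO_P(e\one)$ with $e\ge-C$, and a finite right resolution by such sums with $e<C$. Both remain exact on fibres. By the K\"unneth formula, the first gives the upper bound on $q$ in the definition of tameness, and the second gives the lower bound. Thus $\cO_Y$ is $C$-tame.

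Assertion 1 now follows from (\ref{trace}.3). Assertion 2 follows from \ref{gain}, since (\ref{odds}) implies $\ph'\ge\ph$.\qed

\section{The uniform lemma}

In this section $Y$, $d$ and $F$ are as in \ref{uniform}, and $\mu=3n+2$.

\subsection{Preliminaries}

Over any field, every strictly increasing sequence of $n+2$ integers is the degree sequence of a pure resolution of a graded module of finite length in $n+1$ variables [ES1, Theorems 0.1 and 5.1]. For $0<s<d$, we therefore have an exact sequence on $\PP^n$
\begin{equation}\label{pure}
0\to\cO(s)^N\to\cO(d)^{\beta_1}\to\cO(2d)^{\beta_2}\to\dots\to\cO((n+1)d)^{\beta_{n+1}}\to0,
\end{equation}
with $N>0$. Taking Euler characteristics of its twists, we see that $Nf(s)=\sum(-1)^{l-1}\beta_lf(ld)$ for every polynomial $f$ of degree at most $n$. By Lagrange interpolation,
\begin{equation}\label{betti}
\frac{\beta_l}N=\prod_{i\ne l}\frac{id-s}{|i-l|\,d}\le\binom{n+1}l .
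\end{equation}
We pull (\ref{pure}) back to $X$ by a finite \emph{linear} projection, and then to $Y$. We cut the result into exact sequences of vector bundles
\begin{equation}\label{short}
0\to Z_l\to B_l\to Z_{l+1}\to0\qquad(1\le l\le n),
\end{equation}
where $B_l=\cO(l\one)^{\beta_l}$, $Z_1=\cO(\frac sd\one)^N$ and $Z_{n+1}=B_{n+1}$.

\begin{lem}\label{vanish}
Let $e\in\ZZ^n$.
\begin{enumerate}
\item If all $|e_i|\ge n+2$, the sheaves $F\otimes B_l(e)$ and $F\otimes Z_l(e)$ have cohomology only in degree $q(e)$.
\item If $e\ge\mu\one$, then $H^1(Y,\cO(e))=H^1(Y,Z_l^\vee(e))=0$.
\item We have $\mathrm{Ext}^1(Z_{l+1},Z_l(\mu\one))=0$.
\end{enumerate}
\end{lem}

\begin{proof}
For $B_l$, assertion 1 is the K\"unneth formula. The right resolution of $Z_l$ by $B_l,\dots,B_{n+1}$ then gives the vanishing below degree $q(e)$. Dualising (\ref{pure}) for $d-s$ and twisting by $d$, we get a left resolution of a sum of copies of $\cO(\frac sd\one)$ by sums of $\cO(-l\one)$, $0\le l\le n$. This gives the vanishing above degree $q(e)$ for $Z_1$, and then for all $Z_l$ by (\ref{short}).

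For $0\le s'<d$, the bundle $\pi_*\cO_X(s')$ is $(n+1)$-regular, by (\ref{r}) and $d\ge r$. Its pull-back to $P$ is $p_*\cO(\frac{s'}d\one)$. So (\ref{linear}) shows that $\cO(x)$ has no higher cohomology for $x\in\Lambda_d$, $x\ge(2n+1)\one$. Now $Z_l$ has a finite left resolution by sums of $\cO(x)$ with $x\ge0$, and $Z_l^\vee$ has one with $x\ge-(n+1)\one$. The latter gives 2, and the tensor product of two such resolutions gives 3.
\end{proof}

It follows that, for $x\in\Lambda_d$ with all $|x_i|\ge n+3$, the cohomology of $F(x)$ lies in degree $q(x)$. The function $\chi(F(x))$ is polynomial on $\Lambda_d$. It equals $\rho\prod x_i$ on $\ZZ^n$, hence everywhere. This proves (\ref{uniform}.1).

\subsection{Pairs with an integral endpoint}

\begin{prop}\label{integral}
There is an integer $h=h(n)$ such that every $h$-wide pair $(x,b)$ with $x\in\Lambda_d$ and $b\in\ZZ^n$ is semistable.
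\end{prop}

\begin{proof}
Put $R=n(\mu+1)+n+1$, and let $h\ge4(R+\mu+2)$ be even. Write $x=c+\frac sd\one$ with $c\in\ZZ^n$ and $0\le s<d$. If $s=0$ we conclude by (\ref{trace}.4), since $F$ is $0$-tame. So we suppose $s>0$.

Let $V\subset M(x)$, and let $\ph'$ be the density of $V'=V\cdot H(b-x)$. We saturate $V$ with respect to $V'$ (compare [AK]). For any vector bundle $Q$ on $Y$, put $M(Q)=H^{q(b)}(Y,F\otimes Q)$ and
$$\oV(Q)=\{v\in M(Q)\ :\ u(v)\in V'\text{ for every }u:Q\to\cO(b)\}.$$
This is an additive subfunctor of $M$, with $V\subset\oV(\cO(x))$ and $\oV(\cO(b))\subset V'$.

Let $0\to Q'\to Q\to Q''\to0$ be an exact sequence of bundles on which $M$ is exact, and suppose $\mathrm{Ext}^1(Q'',\cO(b))=0$. Every map $Q'\to\cO(b)$ then extends to $Q$, so that
\begin{equation}\label{left}
0\to\oV(Q')\to\oV(Q)\to\oV(Q'')\quad\text{is exact.}
\end{equation}
We will apply this to twists of (\ref{short}), and to the sequences
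\begin{equation}\label{euler}
0\to Q(e-\ep_i)\to Q(e)^2\to Q(e+\ep_i)\to0\qquad(Q=\cO\text{ or }Z_l)
\end{equation}
coming from the $i$-th factor $\PP^1$. All the twists used will lie between $c-R\one$ and $b-\mu\one$, so both hypotheses will hold by \ref{vanish}.

For $e\in\ZZ^n$ with $c-R\one\le e\le b$, let $\ph(e)$ be the density of $\oV(\cO(e))$. By (\ref{trace}.4), this function is non-decreasing in each coordinate. We put
$$\ph_0=\ph(c-R\one),\qquad\delta=\ph'-\ph_0\ge0 .$$
We write $\|\cdot\|$ for the maximum norm.

\noindent{\bf First step.} We show that the density is nearly constant around $c$:
\begin{equation}\label{flat}
0\le\ph(e)-\ph_0\le16nR\,\delta/h\qquad\text{for }\|e-c\|\le R .
\end{equation}
Fix such an $e$ and an index $i$. For $e_i\le t\le e_i+h/2$, let $g(t)=\ph(e+(t-e_i)\ep_i)$, and put $\Delta(t)=g(t+1)-g(t)$. By (\ref{left}) and (\ref{euler}), the dimension of $\oV$ is a convex function along this segment. It is a constant multiple of $|t|\,g(t)$, and $t$ does not change sign. Convexity therefore reads
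$$t(t+1)\,\Delta(t)\ge(t-1)t\,\Delta(t-1).$$
Since $|e_i|\ge h/2$, we have $t(t+1)\le4e_i(e_i+1)$ on the segment. Hence $\Delta(t)\ge\Delta(e_i)/4$. The $h/2$ increments $\Delta(t)$ add up to at most $\delta$, so $\Delta(e_i)\le8\delta/h$. Going from $c-R\one$ to $e$ in at most $2nR$ unit steps, we get (\ref{flat}).

\noindent{\bf Second step.} We carry this estimate along the pure resolution. Put
$$\partial(Q)=\dim\oV(Q)-\ph_0\dim M(Q),\qquad\omega=N\,m(x)\,\delta/h .$$
We write $O(\omega)$ for a quantity bounded in absolute value by $\omega$ times a constant depending only on $n$. We have $m(e)\le2^nm(x)$ for $\|e-c\|\le R$. So (\ref{flat}) and (\ref{betti}) give
\begin{equation}\label{B}
\partial(B_l(e))=O(\omega)\qquad\text{for }\|e-c\|\le n(\mu+1).
\end{equation}
We prove by descending induction on $l$ that
\begin{equation}\label{Z}
\partial(Z_l(e))=O(\omega)\qquad\text{for }\|e-c\|\le(l-1)(\mu+1).
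\end{equation}
For $l=n+1$ this is (\ref{B}). Let $l\le n$, let $e$ be as in (\ref{Z}), and write $Z=Z_{l+1}$.

Suppose that $e-\mu\one\le e'$ and $e'+\ep_i\le e$. By (\ref{left}) and the exactness of $M$ on (\ref{euler}), the cokernel of the multiplication $\oV(Z(e'))^2\to\oV(Z(e'+\ep_i))$ has dimension
$$\partial(Z(e'+\ep_i))-2\,\partial(Z(e'))+\partial(Z(e'-\ep_i)).$$
This is $O(\omega)$ by the induction hypothesis. Thus a subspace of codimension $\nu$ in $\oV(Z(e'))$ generates one of codimension at most $2\nu+O(\omega)$ in $\oV(Z(e'+\ep_i))$. After $n\mu$ such steps, we find that
$$\oV(Z(e-\mu\one))\cdot H(\mu\one)\quad\text{has codimension }O(\omega)\text{ in }\oV(Z(e)).$$
By (\ref{vanish}.3), every map $Z(e-\mu\one)\to Z(e)$ lifts to $B_l(e)$. As $\oV$ is a functor, the subspace just displayed lies in the image of $\oV(B_l(e))\to\oV(Z(e))$. The cokernel of this map therefore has dimension $O(\omega)$. Applying (\ref{left}) to (\ref{short}), we obtain
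$$\partial(Z_l(e))=\partial(B_l(e))-\partial(Z(e))+O(\omega)=O(\omega),$$
which proves (\ref{Z}).

\noindent{\bf Final step.} We have $Z_1(c)=\cO(x)^N$ and $V\subset\oV(\cO(x))$. So (\ref{Z}), for $l=1$ and $e=c$, gives
$$\ph(V)\le\ph_0+A\,\delta/h ,$$
where $A$ depends only on $n$ and not on $h$. If we also take $h\ge A$, the right-hand side is at most $\ph_0+\delta=\ph'$.
\end{proof}

\subsection{Arbitrary pairs}

\noindent{\bf Proof of (\ref{uniform}.2).} Let $h$ be as in \ref{integral}, and put $h_2=2h+1$. Given an $h_2$-wide pair $(x,y)$, define $b\in\ZZ^n$ by $b_i=\lceil x_i\rceil+h$. Both $(x,b)$ and $(b,y)$ are $h$-wide, and the first is semistable by \ref{integral}.

We have $p_*F^D\simeq\cO_P(-\one)^\rho$, so \ref{integral} also shows that $(-y,-b)$ is semistable for $F^D$. Let $W\subset M(b)$ and $W'=W\cdot H(y-b)$. Under (\ref{serre}), their annihilators satisfy $W'^\perp\cdot H(y-b)\subset W^\perp$. Hence $1-\ph(W')\le1-\ph(W)$, and $(b,y)$ is semistable for $F$.

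Since $H(b-x)\cdot H(y-b)\subset H(y-x)$, the pair $(x,y)$ is semistable.\qed

\end{document}
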